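\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Germs}{\operatorname{Diff}(\bbC,0)}
\newcommand{\Circ}{\operatorname{Diff}^{\omega}_{+}(S^1)}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Countable centralizers]{Countable centralizers of holomorphic germs and of analytic circle diffeomorphisms}
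\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $f$ be a germ of holomorphic diffeomorphism of $(\bbC,0)$ with irrational rotation number. P\'erez-Marco showed that $f$ can be nonlinearizable and have an uncountable centralizer, while Avila, Cheraghi and Eliad showed that the centralizer can consist of the iterates of $f$ alone. We determine all the countable groups which occur as centralizers: they are the abelian groups which have an element of infinite order and whose finite subgroups are cyclic. The answer is the same for analytic circle diffeomorphisms with irrational rotation number. In particular $\bbZ^N$ is a centralizer for every $N\geq 1$, and the rotation numbers of its generators can be prescribed in a residual subset of $\bbR^N$. The proof has a parallel in Biswas' idea of renormalizing a commuting family with respect to a changing member and pulling back symmetries of the renormalized family.

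\smallskip

\begin{center}
{\em AMS Subject Classification: 37F50, 37E10}
\end{center}
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The centralizer of a germ $f(z)=e^{2\pi i\alpha}z+O(z^2)$, $\alpha\in\bbR\setminus\bbQ$, is the group of elements of $\Germs$ which commute with $f$. If $f$ is linearizable this group is isomorphic to $\bbC^*$. Otherwise all its elements have multipliers of modulus one, and the rotation number embeds it in $\bbR/\bbZ$. The rotation number also embeds in $\bbR/\bbZ$ the centralizer of any element with irrational rotation number of $\Circ$, the group of orientation preserving analytic circle diffeomorphisms. A basic problem is to decide which groups arise in this way; see \cite{PM1}, \cite{B2} and the introduction of \cite{ACE}.

\medskip

The centralizer of a nonlinearizable germ is small. Moser \cite{M} discovered that a simultaneous Diophantine condition on the rotation numbers of commuting maps is enough to linearize them, and for germs this was weakened to conditions of Brjuno type by Biswas \cite{B1} and Raissy \cite{R}. P\'erez-Marco \cite{PM2} observed that the rotation numbers of the centralizer form a set of zero capacity. Nevertheless he constructed in \cite{PM1} nonlinearizable germs and analytic circle diffeomorphisms with uncountable centralizers, which may contain infinitely many elements of finite order. At the other extreme, Avila, Cheraghi and Eliad \cite{ACE} found quadratic germs and maps in the Arnold family, with irrational rotation numbers, which commute only with their iterates. Smooth circle diffeomorphisms with this property were constructed earlier by Yoccoz \cite{Y}. Biswas \cite{B2} showed that every infinite subgroup of $\bbQ/\bbZ$ is isomorphic to a maximal abelian subgroup of $\Germs$.

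\medskip

These results leave open what lies between the two extremes. P\'erez-Marco's construction gives commuting nonlinearizable maps with independent rotation numbers, but it gives uncountably many further symmetries with them. We know of no earlier example of a countable centralizer of rank greater than one, for instance $\bbZ^2$. We give a complete answer for countable groups:

\begin{theorem}\label{classification}
For a countable group $A$ the following are equivalent.
\begin{enumerate}
\item $A$ is abelian, it has an element of infinite order, and its finite subgroups are cyclic.
\item $A$ is isomorphic to the centralizer in $\Germs$ of a germ with irrational rotation number.
\item $A$ is isomorphic to the centralizer in $\Circ$ of a diffeomorphism with irrational rotation number.
\end{enumerate}
For each such $A$, the rotation number in (2) and (3) can be prescribed in a residual subset of $\bbR/\bbZ$.
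\end{theorem}

For free abelian groups of finite rank all the rotation numbers can be prescribed. Recall that for Lebesgue almost every choice of them the maps are linearizable.

\begin{theorem}\label{generic}
Let $N\geq1$. For $(\alpha_1,\dots,\alpha_N)$ in a residual subset of $\bbR^N$ there are commuting germs $f_1,\dots,f_N$, with rotation numbers $\alpha_1,\dots,\alpha_N$, which generate a group isomorphic to $\bbZ^N$ and equal to the centralizer of each of its nontrivial elements. The same holds in $\Circ$.
\end{theorem}

The circle diffeomorphisms can be taken smoothly linearizable. This describes the times at which a smooth periodic flow can be analytic; see Eynard-Bontemps \cite{E} for the times at which a flow is smooth. Let $R_t$ denote the rotation by $t\in\bbR/\bbZ$.

\begin{theorem}\label{times}
Let $A$ be a countable group satisfying (1). There is a $C^\infty$ diffeomorphism $h$ of the circle such that the set of $t\in\bbR/\bbZ$ for which $h^{-1}\circ R_t\circ h$ is analytic is a group isomorphic to $A$.
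\end{theorem}

In the appendix we deduce the list of countable maximal abelian subgroups of $\Germs$ and of $\Circ$. We do not classify the uncountable centralizers, and we do not give an explicit arithmetic description of the residual sets.

\medskip

The proof bears some resemblance to the scheme of \cite{B1}. There a commuting family is renormalized with respect to one of its members, which may be changed at each step, and symmetries of the renormalized family are pulled back by the uniformizing map. The aim is to collect many symmetries on one disk. We use analogous operations for the opposite purpose. We pull back symmetries having critical points. A map which commutes with the family and is defined on a given disk must then send these critical points to one another, which leaves finitely many possibilities for it.

The difficulty is that a critical point lying on a closed path of the pseudogroup imposes a permanent linear relation on the rotation numbers. We remove these closed paths by renormalizing several times, at linearly independent rational rotation vectors (Section \ref{iterating}). Passing to a limit of conjugates of rational rotations is the method of Anosov and Katok \cite{AK}. The entire functions without critical points in Section \ref{iterating} play the part of the tube-log Riemann surfaces of \cite{PM1}. The compactness argument of Lemma \ref{semicontinuity} is adapted from \cite{ACE}.

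\section{Lifts and rotation vectors.}

We treat germs and circle maps together, by lifting them through $z\mapsto e^{2\pi iz}$. Write $T_t(z)=z+t$ and $T=T_1$. Define the {\it height} of $z\in\bbC$ by
$$
H(z)=-\Im z\quad\hbox{(germ case)},\qquad H(z)=|\Im z|\quad\hbox{(circle case)}.
$$
A {\it collar} is a set $\{H\leq y\}$, where $y\in\bbR$ in the germ case and $y>0$ in the circle case. Its quotient by $T$ is a closed punctured disk or a closed annulus. We always fill in the puncture, so collars are compact modulo $T$. We fix once and for all the collar $V=\{H\leq2\}$.

\medskip

Let $\GG$ be the group of holomorphic maps $F$ which are defined on some collar, commute with $T$, and satisfy the following condition. In the germ case, $F(z)-z$ has a real limit as $\Im z\to+\infty$. In the circle case, $F$ is real on $\bbR$ and $F'>0$ there. Maps which agree on a collar are identified. The quotient $\GG/\langle T\rangle$ is the group of germs with multiplier of modulus one, or the group $\Circ$. We write $\rot F\in\bbR$ for the rotation number and $Z(F)$ for the centralizer of $F$ in $\GG$. The following facts are classical.

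\medskip

\noindent (G1) The rotation number is invariant under conjugacy, additive on commuting elements, and continuous for uniform convergence on a collar. Two elements of $\GG$ commute as soon as their images in $\GG/\langle T\rangle$ do.

\smallskip

\noindent (G2) If $\rot F$ is irrational then $\rot:Z(F)\to\bbR$ is an injective homomorphism. This is because $F$ is conjugate to a translation, formally in the germ case and topologically, by Denjoy's theorem, in the circle case.

\smallskip

\noindent (G3) If $F_j\to F$ and $G_j\to G$ in $\GG$, uniformly on a collar, then for large $j$ the maps $F_j\circ G_j$ are holomorphic on a common collar, and they converge there to $F\circ G$. So relations pass to the limit.

\smallskip

\noindent (G4) By Koenigs' theorem, if a family of germs commutes with a germ whose multiplier has modulus different from one, then the family is simultaneously linearizable. It then commutes with uncountably many germs whose multipliers have modulus one.

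\medskip

For $m\geq1$ let $B_m=\{H\leq-m\}$ in the germ case and $B_m=\{H\leq1/m\}$ in the circle case. Let $\KK_m$ be the set of $G\in\GG$ which extend holomorphically to the interior of $B_m$ and satisfy there
$$
|G(z)-z|\leq m,\qquad |G'(z)|\geq1/m .
$$
The union of the $\KK_m$ is $\GG$. By Montel's theorem $\KK_m$ is compact for uniform convergence on the smaller collars. We can therefore fix a collar $B_m'$ in the interior of $B_m$ such that $G(B_m')\subset V$ for all $G\in\KK_m$.

\medskip

Fix a countable torsion-free abelian group $L$ and a nonzero element $u\in L$. The group to be realized is $L/\bbZ u$. A {\it rotation vector} is a homomorphism $\rho:L\to\bbR$ with $\rho(u)=1$. Let $\RR$ be the space of rotation vectors, with the topology of pointwise convergence. A basis of $L\otimes\bbQ$ containing $u$ identifies $\RR$ with $\bbR^J$ for a finite or countable set $J$. So $\RR$ is completely metrizable, and the injective rotation vectors form a residual subset. If $\Gamma\subset L$ is a finitely generated subgroup containing $u$, restriction is an open map from $\RR$ onto the affine hyperplane $\{\theta(u)=1\}$ of $\Hom(\Gamma,\bbR)$.

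\section{Renormalization of marked families.}

\subsection{Marked uniformizing maps}

By a {\it uniformizing map} we mean an element $W$ of $\GG$ which is an entire function. It defines the flow
$$
W^{[t]}=W^{-1}\circ T_t\circ W\in\GG,\qquad t\in\bbR .
$$
It has finitely many critical points in $V$ modulo $T$. We write $\deg c\geq2$ for the local degree of $W$ at a critical point $c$.

\begin{defn}\label{model}
A model $M$ consists of a rotation vector $\rho$, a uniformizing map $W$, a finite set $E\subset L$, a collar $U_e\subset V$ for each $e\in E$, and a marking $\lambda:\CC\to\Gamma$. Here $\CC$ is the set of critical points of $W$ in $V$, and $\Gamma$ is the group generated by $E$ and $u$. We require:

\smallskip

\noindent {\rm(M1)} For $e\in E$, the map $F_e:=W^{[\rho(e)]}$ extends holomorphically to a collar larger than $U_e$, has no critical point in $U_e$, and sends $U_e$ into the interior of $V$.

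\smallskip

\noindent {\rm(M2)} We have $\lambda(c+1)=\lambda(c)+u$ for $c\in\CC$, and $\lambda(F_e(c))=\lambda(c)+e$ for $c\in\CC\cap U_e$. In the circle case $\lambda(\bar c)=\lambda(c)$.

\smallskip

\noindent {\rm(M3)} The number $b(c):=W(c)-\rho(\lambda(c))$ depends only on $\deg c$, up to complex conjugation in the circle case.
\end{defn}

By (M1) the identity $W\circ F_e=W+\rho(e)$ holds on $U_e$, and $F_e$ preserves the local degree of $W$. In particular $F_e(c)\in\CC$ in (M2).

\medskip

We say that a model $\tilde M$ {\it refines} $M$ if three conditions hold: $E\subset\tilde E$, with the same collars for the elements of $E$; $\CC\subset\tilde\CC$, with the same degrees and marking on $\CC$; and the degrees on $\tilde\CC\setminus\CC$ are larger than all degrees on $\CC$. This relation is transitive. We then put
$$
\dist(M,\tilde M)=\max_{e\in E}\ \sup_{U_e}|F_e-\tilde F_e| .
$$
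In the circle case we add to this the norm of $W-\tilde W$ in $C^k(\bbR)$, where $k=\#E$. The triangle inequality holds along chains of refinements.

Any $e\in L\setminus E$ can be {\it adjoined} to $E$: choose $U_e$ so small that (M1) holds and $U_e\cap\CC=\emptyset$. This gives a refinement at distance zero.

\subsection{Varying the rotation vector}

The marking is what allows the maps $F_e$ to be continued across the critical points when $\rho$ moves.

\begin{lemma}\label{deformation}
Let $M$ be a model. For every $\tilde\rho\in\RR$ close enough to $\rho$ there is a refinement $M(\tilde\rho)$ of $M$ with rotation vector $\tilde\rho$ and with the same $E$ and $\CC$. As $\tilde\rho\to\rho$, its uniformizing map tends to $W$ uniformly on every collar, and $\dist(M,M(\tilde\rho))\to0$.
\end{lemma}

\noindent{\bf Proof:} Put $\chi=\tilde\rho-\rho$. Since $\chi(u)=0$, the function $c\mapsto\chi(\lambda(c))$ on $\CC$ is $T$-periodic. By Hermite interpolation there is a polynomial $\sigma$ in $e^{2\pi iz}$, without constant term and depending linearly on the finitely many numbers $\chi(\lambda(c))$, such that
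$$
\sigma(z)=\chi(\lambda(c))+O\big((z-c)^{\deg c}\big)\qquad\hbox{at every }c\in\CC .
$$
In the circle case replace $\sigma(z)$ by $\frac12\big(\sigma(z)+\overline{\sigma(\bar z)}\big)$, which satisfies the same conditions at $\CC$ by (M2).

Let $\tilde W=W+\sigma$. The quotient $\sigma'/W'$ is holomorphic on $V$ and tends to zero uniformly as $\tilde\rho\to\rho$. So $\tilde W$ is a uniformizing map with the same critical points in $V$ as $W$, of the same degrees. We have $\tilde W(c)-\tilde\rho(\lambda(c))=b(c)$, which gives (M3). By (M2),
\begin{equation}\label{values}
\tilde W(F_e(c))=\tilde W(c)+\tilde\rho(e)\qquad\hbox{for }c\in\CC\cap U_e .
\end{equation}

It remains to continue $F_e$. On a small disk around each point $p\in U_e$ we solve
$$
\tilde W\circ\tilde F=\tilde W+\tilde\rho(e)
$$
by a holomorphic map $\tilde F$ which tends to $F_e$ as $\tilde\rho\to\rho$. If $p$ is not critical for $W$ then neither is $F_e(p)$, and we use the inverse function theorem. At the puncture we do the same with $e^{2\pi i\tilde W}$. If $p$ is critical of degree $n$, write
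$$
\tilde W-\tilde W(p)=\tilde\xi^{\,n}\ \hbox{ near }p,\qquad
\tilde W-\tilde W(F_e(p))=\tilde\zeta^{\,n}\ \hbox{ near }F_e(p),
$$
where the local coordinates $\tilde\xi,\tilde\zeta$ converge to coordinates $\xi,\zeta$ with $\zeta\circ F_e=\xi$. By \eqref{values}, the map $\tilde F=\tilde\zeta^{-1}\circ\tilde\xi$ is a solution, and $\tilde F(p)=F_e(p)$.

Fix finitely many of these disks which cover $U_e$ modulo $T$. Near a noncritical point there is only one solution close to $F_e$. Hence, for $\tilde\rho$ close to $\rho$, the local solutions agree on overlaps, and they agree with $\tilde W^{[\tilde\rho(e)]}$ near the puncture or the real axis. They define a map $\tilde F_e$ on a fixed collar larger than $U_e$, which converges uniformly to $F_e$. This gives (M1). Since $\tilde F_e=F_e$ on $\CC\cap U_e$, (M2) holds as well. $\diamond$

\subsection{Pulling back from the renormalized plane}\label{pulling}

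Suppose now that $\rho$ is rational on $\Gamma$, say $\rho(\Gamma)=q^{-1}\bbZ$. Then $qW$ conjugates the member of the family with rotation number $1/q$ to $T$, and the family renormalized with respect to this member consists of powers of $T$. It therefore has many symmetries, and we pull them back. If $\kappa$ is a uniformizing map commuting with $T_{1/q}$, then
\begin{equation}\label{same}
(\kappa\circ W)^{[\rho(e)]}=F_e,\qquad \kappa(W(c))-\rho(\lambda(c))=\kappa(b(c))
\end{equation}
for $e\in E$ and $c\in\CC$. The next lemma follows at once.

\begin{lemma}\label{unramified}
If $\kappa$ commutes with $T_{1/q}$ and has no critical points, replacing $W$ by $\kappa\circ W$ gives a refinement of $M$ with the same $\rho$, $E$, $\CC$ and the same maps $F_e$.
\end{lemma}

We will use two explicit kinds of symmetries. Given $x\in\bbR$, put
$$
\phi(w)=e^{2\pi iq(w-x)}\quad\hbox{(germ case)},\qquad \phi(w)=\cos2\pi q(w-x)\quad\hbox{(circle case)}.
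$$
This function is positive on the line $\Re w=x$. Given $\eta>0$, define $\kappa$ by
$$
\hbox{(I)}\quad\kappa'=e^{\eta\phi}/I,\qquad\hbox{or}\qquad\hbox{(II)}\quad\kappa'=(1-\eta\phi)^{n-1}/I ,
$$
where $n\geq2$ is an integer and $I$ is the mean of the numerator on $[0,1]$. In the germ case $I=1$, and we normalize by $\kappa(w)-w\to0$ as $\Im w\to+\infty$. In the circle case we normalize by $\kappa(x)=x$, and we require $\eta<1$ in (II). Then $\kappa$ is a uniformizing map commuting with $T_{1/q}$. In the circle case, if $q\to\infty$ and $\eta$ is exponentially small in $q$ (with $n$ fixed), then $I\to1$ and $\kappa\to\id$ in $C^\infty(\bbR)$.

\medskip

The critical points created by a symmetry of type (II) have to be marked. For any model, consider the oriented graph with vertex set $V$ which has an edge of weight $u$ from $z$ to $z+1$ for $z\in V$, and an edge of weight $e$ from $z$ to $F_e(z)$ for $e\in E$ and $z\in U_e$. A {\it loop} is a closed path in this graph, whose edges may be crossed in either direction. Its {\it weight} is the signed sum of the weights of its edges, an element of $\Gamma$. The function $H\circ W$ is constant along a loop, and its value is the {\it level} of the loop. The weight of any loop lies in the kernel of $\rho$.

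\begin{lemma}\label{ramified}
Suppose that $\rho(\Gamma)=q^{-1}\bbZ$. Let $z_1\in V$ be such that $w_1=W(z_1)$ is not real and does not belong to $W(\CC)+q^{-1}\bbZ$. Suppose that every loop of level $H(w_1)$ has weight zero. Let $\kappa$ be of type (II), with $x=\Re w_1$, with $\eta=1/\phi(w_1)$, and with $n$ larger than all the degrees on $\CC$. Then $\kappa\circ W$ is the uniformizing map of a refinement of $M$ which has the same $\rho$, $E$ and $F_e$, and in which $z_1$ is a critical point.
\end{lemma}

\noindent{\bf Proof:} The critical points of $\kappa$ are the points of $w_1+q^{-1}\bbZ$ and, in the circle case, their conjugates. They have degree $n$. Let
$$
X=\{z\in V:W(z)\in w_1+q^{-1}\bbZ\}.
$$
The critical points of $\kappa\circ W$ in $V$ are those of $\CC$, with unchanged degrees, and those of $X$, with degree $n$. In the circle case we must add the conjugate set $\overline X$, which is disjoint from $X$.

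The set $X$ is a union of components of the graph. In each of these components choose a vertex $z$, and choose $\lambda(z)\in\Gamma$ with $\rho(\lambda(z))=W(z)-w_1$. Extend $\lambda$ to the component by adding the weights along paths. This is well defined because the loops in $X$ have weight zero. Then (M2) holds on $X$, and $W=w_1+\rho\circ\lambda$ there, so that
$$
\kappa\circ W-\rho\circ\lambda=\kappa(w_1)\qquad\hbox{on }X.
$$
In the circle case put $\lambda(\bar z)=\lambda(z)$ for $z\in X$. Keep the old marking on $\CC$. Together with \eqref{same}, this proves (M1), (M2) and (M3). $\diamond$

\subsection{Iterating the renormalization}\label{iterating}

We now arrange the hypothesis on loops in Lemma \ref{ramified}. For a model $M$ and a real number $y$, always taken positive in the circle case, let
$$
\Omega_y=\{z\in V:H(W(z))\geq y\}.
$$
This set is compact modulo $T$, and it is a union of components of the graph. We say that a rotation vector $\theta$ is {\it recorded above $y$} if there is a locally constant function $\nu:\Omega_y\to\bbR$ such that
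$$
\nu(z+1)=\nu(z)+1,\qquad \nu(F_e(z))=\nu(z)+\theta(e)\quad\hbox{for }e\in E,\ z\in\Omega_y\cap U_e .
$$
In that case $\theta$ vanishes on the weight of every loop of level at least $y$. A record survives when the rotation vector of the model is changed:

\begin{lemma}\label{persistence}
If $\theta$ is recorded above $y$ in $M$ and $y_1>y$, then $\theta$ is recorded above $y_1$ in $M(\tilde\rho)$ for all $\tilde\rho$ close enough to $\rho$.
\end{lemma}

\noindent{\bf Proof:} By compactness there is $\delta>0$ such that $\nu$ takes equal values at any two points of $\Omega_y$ at distance less than $\delta$. For $\tilde\rho$ close to $\rho$, the set $\tilde\Omega_{y_1}$ of the model $M(\tilde\rho)$ lies in $\Omega_y$, and $|\tilde F_e-F_e|<\delta$ on $U_e$. If $z\in\tilde\Omega_{y_1}\cap U_e$, then both $F_e(z)$ and $\tilde F_e(z)$ lie in $\Omega_y$. Hence $\nu(\tilde F_e(z))=\nu(F_e(z))=\nu(z)+\theta(e)$. $\diamond$

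\medskip

Each renormalization adds one record.

\begin{lemma}\label{recording}
Let $M$ be a model in which $\Gamma$ has rank at least two, and let $z_0\in V$. Suppose that $\theta_1,\dots,\theta_j$, $j\geq0$, are recorded above some $y<H(W(z_0))$, and that their restrictions to $\Gamma$ span a proper subspace $P$ of $\Hom(\Gamma,\bbR)$. Then there are refinements $\tilde M$ with the same $E$ and $\CC$, with $\dist(M,\tilde M)$ arbitrarily small and $\tilde\rho$ arbitrarily close to $\rho$, such that $\tilde\rho|_\Gamma\notin P$ and
$$
\theta_1,\dots,\theta_j,\tilde\rho\ \hbox{ are recorded above some }\tilde y<H(\tilde W(z_0)).
$$
\end{lemma}

\noindent{\bf Proof:} Fix $y_1$ with $y<y_1<H(W(z_0))$. The hyperplane $\{\theta(u)=1\}$ of $\Hom(\Gamma,\bbR)$ has positive dimension, and it meets $P$ in a proper affine subspace or not at all. So we can let $\tilde\rho$ tend to $\rho$ along a sequence with $\tilde\rho|_\Gamma\notin P$, $\tilde\rho(\Gamma)=q^{-1}\bbZ$ and $q\to\infty$.

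Let $W_1$ be the uniformizing map of $M(\tilde\rho)$, and let $w_0=W_1(z_0)$. Far enough along the sequence we have $H(w_0)>y_1+1/q$, and the $\theta_i$ are recorded above $y_1$ in $M(\tilde\rho)$. The numbers $Y=\sup_VH\circ W_1$ remain bounded. Let $\kappa$ be of type (I), with
$$
x=\Re w_0,\qquad\eta=q/\phi(w_0).
$$
By Lemma \ref{unramified}, $\tilde W=\kappa\circ W_1$ defines a refinement $\tilde M$ with the same maps $F_e$ as $M(\tilde\rho)$. In the circle case $\eta\leq q/\cosh(2\pi qy_1)$, so $\kappa\to\id$ in $C^\infty(\bbR)$. In both cases $I\to1$ and $\dist(M,\tilde M)\to0$.

Integrating along vertical lines, we have for real $s,t$
\begin{align*}
H(\kappa(s+it))&=-t+\int_t^\infty\big(\Re\kappa'(s+iv)-1\big)\,dv&&\hbox{(germ case)},\\
H(\kappa(s+it))&=\Big|\int_0^t\Re\kappa'(s+iv)\,dv\Big|&&\hbox{(circle case)}.
\end{align*}
These formulas give three properties of $\kappa$.

\smallskip

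\noindent (a) Since $|\phi(s+iv)|\leq\phi(x+iv)$, we have $|\kappa'(s+iv)|\leq\kappa'(x+iv)$. So on each horizontal line $H\circ\kappa$ is largest at $\Re w=x$. On the line $\Re w=x$ it is a strictly increasing function of $H(w)$. Therefore
$$
\sup_{H(w)\leq y_1}H(\kappa(w))<H(\kappa(w_0)).
$$

\noindent (b) On the lines $\Re w\in x+\frac1{2q}+q^{-1}\bbZ$ we have $\phi<0$. Also $I\geq1$, by Jensen's inequality in the circle case. So $0<\kappa'\leq1$ on these lines, and $H(\kappa(w))\leq H(w)$ there.

\smallskip

\noindent (c) On the part of the line $\Re w=x$ where $H(w_0)-1/q\leq H(w)\leq H(w_0)$, we have $\phi\geq e^{-2\pi}\phi(w_0)$, and hence $\kappa'\geq\exp(e^{-2\pi}q)/I$. It follows that $H(\kappa(w_0))\to\infty$ along the sequence.

\smallskip

By (a) and (c), far enough along the sequence we can choose $\tilde y$ with
$$
\max\Big(Y,\ \sup_{H(w)\leq y_1}H(\kappa(w))\Big)<\tilde y<H(\kappa(w_0))=H(\tilde W(z_0)).
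$$
Let $\tilde\Omega=\{z\in V:H(\tilde W(z))\geq\tilde y\}$. On $\tilde\Omega$ we have $H\circ W_1>y_1$, so $\theta_1,\dots,\theta_j$ are recorded above $\tilde y$ in $\tilde M$. By (b), and since $\tilde y>Y$, the set $W_1(\tilde\Omega)$ does not meet the lines in (b). Therefore
$$
\nu(z)=\frac1q\Big\lfloor q\big(\Re W_1(z)-x\big)+\frac12\Big\rfloor
$$
is locally constant on $\tilde\Omega$. Since $W_1\circ\tilde F_e=W_1+\tilde\rho(e)$ and $q\tilde\rho(e)\in\bbZ$, this function records $\tilde\rho$. $\diamond$

\begin{prop}\label{creation}
Let $M$ be a model in which $\Gamma$ has rank at least two, and let $U\subset V$ be a collar. There are refinements $\tilde M$ with the same $E$, with $\dist(M,\tilde M)$ arbitrarily small and $\tilde\rho$ arbitrarily close to $\rho$, which have a critical point in $U$.
\end{prop}

\noindent{\bf Proof:} Choose $z_0$ in the interior of $U$ with $W(z_0)\notin\bbR$. Apply Lemma \ref{recording} as many times as the rank of $\Gamma$, starting with $j=0$. After an arbitrarily small change we may thus assume that rotation vectors $\theta_i$ whose restrictions span $\Hom(\Gamma,\bbR)$ are recorded above some $y<H(W(z_0))$.

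Fix $y_1$ with $y<y_1<H(W(z_0))$. Pass to a model $M(\tilde\rho)$, with uniformizing map $W_1$, where $\tilde\rho$ is close to $\rho$ and $\tilde\rho(\Gamma)=q^{-1}\bbZ$ with $q$ large. By Lemma \ref{persistence}, the weight of any loop of level at least $y_1$ is annihilated by all the $\theta_i$. Since $\Gamma$ is torsion-free, this weight is zero.

As $W_1$ is an open map, there is $z_1\in U$ near $z_0$ such that $w_1=W_1(z_1)$ has height greater than $y_1$, is not real, and avoids the countable set $W_1(\CC)+q^{-1}\bbZ$. Apply Lemma \ref{ramified}, with $n$ independent of $q$. This makes $z_1$ a critical point and does not change the maps $F_e$. In the circle case $\eta\leq1/\cosh(2\pi qy_1)$, so $\kappa$ is as close to the identity in $C^\infty(\bbR)$ as we wish. $\diamond$

\section{Computing the centralizer}

Suppose that a model $M$ has a critical point $c_m$ in $B_m'$. Define the finite set
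\begin{equation}\label{list}
S_m=\{\lambda(c)-\lambda(c_m):\ c\in\CC,\ \deg c=\deg c_m,\ |c-c_m|\leq m\}\subset L .
\end{equation}
The same set controls the symmetries of all later models.

\begin{lemma}\label{finite}
Let $\tilde M$ be any refinement of $M$. If $\tilde W^{[t]}\in\KK_m$ then $t\in\tilde\rho(S_m)$.
\end{lemma}

\noindent{\bf Proof:} Let $G=\tilde W^{[t]}$. Since $\tilde W$ is entire, the identity $\tilde W\circ G=\tilde W+t$ holds throughout the interior of $B_m$, where $G'\neq0$. So $c=G(c_m)$ is a critical point of $\tilde W$ of the same degree as $c_m$. It lies in $V$, and $|c-c_m|\leq m$. By the definition of refinement, $c\in\CC$. By (M3),
$$
t=\Re\big(\tilde W(c)-\tilde W(c_m)\big)=\tilde\rho\big(\lambda(c)-\lambda(c_m)\big).\qquad\diamond
$$

\begin{lemma}\label{semicontinuity}
Let $\tilde M$ be a refinement of $M$, and let $a\in\tilde E$ be such that $\tilde\rho(a)$ is irrational. For every $\delta>0$ there is $\epsilon>0$ with the following property. If $F\in\GG$ is holomorphic in the interior of $U_a$ with $|F-\tilde F_a|\leq\epsilon$ there, and if $G\in\KK_m$ commutes with $F$, then $\rot G$ is at distance less than $\delta$ from $\tilde\rho(S_m)$.
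\end{lemma}

\noindent{\bf Proof:} Otherwise there are commuting pairs $F_j,G_j$ with $F_j\to\tilde F_a$, $G_j\in\KK_m$, and $\rot G_j$ at distance at least $\delta$ from $\tilde\rho(S_m)$. A subsequence of $(G_j)$ converges to some $G\in\KK_m$, which commutes with $\tilde F_a$ by (G3). By (G2), $G=\tilde W^{[t]}$ with $t=\rot G$. By (G1), $t\notin\tilde\rho(S_m)$. This contradicts Lemma \ref{finite}. $\diamond$

\medskip

The theorems of the introduction are consequences of the following statement.

\begin{theorem}\label{main}
Let $a\in L$ be linearly independent of $u$. For $\rho$ in a residual subset of $\RR$, $\rho$ is injective and there is a homomorphism $\Phi:L\to\GG$ with
$$
\Phi(u)=T,\qquad\rot\circ\,\Phi=\rho,\qquad Z(\Phi(a))=\Phi(L).
$$
In the circle case there is moreover a $C^\infty$ diffeomorphism $W$ of $\bbR$, commuting with $T$, such that $\Phi(e)=W^{-1}\circ T_{\rho(e)}\circ W$ on $\bbR$ for all $e\in L$.
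\end{theorem}

\noindent{\bf Proof:} We use the Banach--Mazur game, in which two players alternately choose nonempty open sets $\OO_1\supset\NN_1\supset\OO_2\supset\NN_2\supset\cdots$ of $\RR$. A subset of $\RR$ is residual if the second player has a strategy which forces $\bigcap\NN_n$ to lie in it \cite[Theorem 8.33]{K}. Fix a complete metric on $\RR$, and enumerate $L$ without repetition as $e_1=a,e_2,\dots$. Put $\epsilon_0=1$.

Our strategy constructs successive refinements $M_n$, with data $\rho_n$, $W_n$, $F_e^{(n)}$ and $E_n=\{e_1,\dots,e_n\}$, together with numbers $\epsilon_n>0$. When $\OO_n$ has been played, choose a rotation vector $\rho'\in\OO_n$. If $n=1$, take the model with rotation vector $\rho'$, $W=\id$, $E=\{a\}$ and $U_a=\{H\leq1\}$. If $n>1$, take $M_{n-1}(\rho')$ and adjoin $e_n$. In both cases, use Proposition \ref{creation} to create a critical point $c_n\in B_n'$, and then Lemma \ref{deformation} to make the rotation number of $a$ irrational. We do this while keeping the rotation vector in $\OO_n$ and moving by a total distance less than $\epsilon_{n-1}/2$. Call the result $M_n$, and define $S_n$ from $M_n$ and $c_n$ by \eqref{list}.

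Next choose $\epsilon_n\leq\epsilon_{n-1}/2$ so small that:

\smallskip

\noindent (i) for each $m\leq n$, the conclusion of Lemma \ref{semicontinuity} holds for $M=M_m$, $\tilde M=M_n$, $\delta=1/n$ and $\epsilon=2\epsilon_n$;

\smallskip

\noindent (ii) in the circle case, the derivative on $\bbR$ is positive for every real holomorphic map within $2\epsilon_n$ of some $F_e^{(n)}$, $e\in E_n$, in the interior of $U_e$, and for every real map within $2\epsilon_n$ of $W_n$ in $C^1(\bbR)$.

\smallskip

\noindent Finally, play an open neighbourhood $\NN_n$ of $\rho_n$ of diameter less than $1/n$, with closure contained in $\OO_n$, on which the models $M_n(\cdot)$ are defined and at distance less than $\epsilon_n/2$ from $M_n$.

\medskip

In any run of the game $\rho_n$ converges to the unique point $\rho$ of $\bigcap\NN_n$, and $\dist(M_n,M_{n+1})\leq\epsilon_n$. So for each $e\in L$ the maps $F_e^{(n)}$ converge uniformly on $U_e$ to a map $\Phi(e)$, which is within $2\epsilon_n$ of $F_e^{(n)}$ whenever $e\in E_n$. This map belongs to $\GG$; in the circle case we use (ii) here. For each $n$ the map $e\mapsto W_n^{[\rho_n(e)]}$ is a homomorphism sending $u$ to $T$. By (G1) and (G3), $\Phi$ is a homomorphism with $\Phi(u)=T$ and $\rot\circ\,\Phi=\rho$. In the circle case $W_n$ converges in $C^\infty(\bbR)$ to a diffeomorphism $W$, and $W\circ\Phi(e)=W+\rho(e)$ on $\bbR$.

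Let $G\in Z(\Phi(a))$, and choose $m$ with $G\in\KK_m$. By (i), $\rot G$ is within $1/n$ of $\rho_n(S_m)$ for every $n\geq m$. The set $S_m$ is finite and does not depend on $n$, so $\rot G\in\rho(S_m)$.

We have shown that for $\rho$ in a residual set there is a homomorphism $\Phi$ as above with $\rot Z(\Phi(a))\subset\rho(L)$. Intersect this set with the residual set of injective rotation vectors. Then $\rho(a)$ is irrational, and (G2) gives $Z(\Phi(a))=\Phi(L)$. $\diamond$

\medskip

\noindent{\bf Proof of Theorem \ref{classification}:} Suppose that (2) or (3) holds. In the germ case all elements of the centralizer have multipliers of modulus one, by (G4) and countability. By (G1) and (G2), $A$ embeds in $\bbR/\bbZ$, and its image contains an irrational number. This gives (1).

Conversely, assume (1). The divisible hull of $A$ is a direct sum of at most countably many copies of $\bbQ$ and at most one Pr\"ufer $p$-group for each prime $p$. So we may regard $A$ as a subgroup of $\bbR/\bbZ$. Let $L$ be its preimage in $\bbR$, let $u=1$, and let $a\in L$ be irrational. Take $\rho$ and $\Phi$ from Theorem \ref{main}, and let $f$ be the image of $\Phi(a)$ in $\GG/\langle T\rangle$. Its rotation number $\rho(a)$ is irrational. Since $\rho$ is injective, so is $\Phi$. By (G1) the centralizer of $f$ in $\GG/\langle T\rangle$ is
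$$
\Phi(L)/\langle T\rangle\cong L/\bbZ=A .
$$
This proves (3). In the germ case, since this group is countable, (G4) shows that it is the whole centralizer in $\Germs$, which proves (2). Finally, for a basis of $L\otimes\bbQ$ containing $u$ and $a$, the map $\rho\mapsto\rho(a)$ is a coordinate projection of $\RR$. By the Kuratowski--Ulam theorem it sends residual sets to residual sets. $\diamond$

\medskip

\noindent{\bf Proof of Theorem \ref{generic}:} Apply Theorem \ref{main} to the free abelian group $L$ with basis $u,a_1,\dots,a_N$, taking $a=a_1$. Then $\RR=\bbR^N$. Let $f_k$ be the image of $\Phi(a_k)$. As above, these maps generate a group isomorphic to $\bbZ^N$, which is the centralizer of $f_1$. A nontrivial element $g$ of this group has irrational rotation number, because $\rho$ is injective. The centralizer of $g$ is therefore abelian. It contains the group, and its elements commute with $f_1$, so it equals the group. $\diamond$

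\medskip

\noindent{\bf Proof of Theorem \ref{times}:} Take $L$, $\rho$ and $\Phi$ as in the proof of Theorem \ref{classification}, in the circle case, and let $h$ be the circle diffeomorphism induced by $W$. The map $h^{-1}\circ R_t\circ h$ commutes with $f$ and has rotation number $t$. If it is analytic then $t\in\rho(L)/\bbZ$. Conversely, for $t=\rho(e)$ it is induced by $\Phi(e)$, so it is analytic. Finally $\rho(L)/\bbZ\cong A$. $\diamond$

\section{Appendix}

We complete the picture by allowing torsion groups. For germs, the torsion case of the next statement is Biswas' theorem \cite{B2}. The argument below covers circle maps as well.

\begin{prop}
A countable group is isomorphic to a maximal abelian subgroup of $\Germs$ if and only if it is infinite and abelian and its finite subgroups are cyclic. The same holds for $\Circ$.
\end{prop}

\noindent{\bf Proof:} By averaging, a finite subgroup of either group is conjugate to a group of rotations. It is therefore cyclic and not maximal abelian, so the conditions are necessary. Conversely, an abelian centralizer of an element is a maximal abelian subgroup. By Theorem \ref{classification} it remains to realize the groups $L/\bbZ$, where $\bbZ\subset L\subset\bbQ$ and $L/\bbZ$ is infinite.

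Take $u=1$. The only rotation vector is the inclusion, which is injective, so all loops have weight zero. Enumerate $L$ as $e_1,e_2,\dots$, and start from the model with $W=\id$ and $E=\{1\}$. At step $n$, adjoin $e_n$ if it is not yet in $E$, use Lemma \ref{ramified} to create a critical point $c_n\in B_n'$, and define $S_n$ by \eqref{list}. Let $W$ be the resulting uniformizing map. Then adjoin an element $1/q$ of $L$, with $q$ so large that for all $m\leq n$, every $G\in\KK_m$ commuting with $W^{[1/q]}$ has rotation number within $1/n$ of $S_m$.

Such a $q$ exists. Otherwise, for some $m$, we find $q_j\to\infty$ and maps $G_j\in\KK_m$ which commute with $W^{[1/q_j]}$ and converge to some $G\in\KK_m$ with $\rot G\notin S_m$. The function $W\circ G_j\circ W^{-1}-\id$ has period $1/q_j$, so $W\circ G\circ W^{-1}-\id$ is constant. Thus $G=W^{[t]}$ for some $t$, contrary to Lemma \ref{finite}.

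In this construction a map $F_e$ never changes once $e$ has been adjoined. So $e\mapsto F_e$ is an injective homomorphism from $L$ to $\GG$. If $G\in\GG$ commutes with all the $F_e$, then $\rot G\in S_m\subset L$ for some $m$. Composing with one of the $F_e$, we may assume that $\rot G=0$, and we claim that $G=\id$. In the circle case the set of real fixed points of $G$ is nonempty and invariant under all the $F_e$. It is therefore infinite modulo $T$, and $G=\id$ by analyticity. In the germ case, if a germ $z+\beta z^{k+1}+\cdots$ with $\beta\neq0$ commutes with a germ of multiplier $e^{2\pi i/q}$, then $q$ divides $k$. This cannot hold for arbitrarily large $q$, so again $G=\id$.

Hence the image of $L/\bbZ$ is its own centralizer in $\GG/\langle T\rangle$. In the germ case, by (G4), it is also its own centralizer in $\Germs$. $\diamond$

\end{document}
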